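# A Cheeger–Müller theorem for fibered cusps with arbitrary flat coefficients

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compute the renormalized analytic torsion of a manifold with fibered cusps, with no acyclicity or Witt condition on the flat bundle and no parity condition on the dimensions. The difference from Reidemeister torsion is an explicit spectral invariant of the base of the cusp. It vanishes when the fibers are acyclic, and in general it is not topological.

## 1. Introduction

### 1.1 Previous results

On closed manifolds, analytic and Reidemeister torsion are related by the theorems of Cheeger, Müller and Bismut–Zhang [Ch, Mü, BZ]. Albin, Rochon and Sher [ARS1] treated a manifold $M$ with fibered cusps, whose boundary at infinity is a bundle $Z\to H\to Y$. They proved
$$T(M,F)=\tau(\bar M,H)\,\tau(H)^{1/2}\tag{1.1}$$
when $\dim M$ is odd, $\dim Y$ is even, $F$ is unimodular and $H^*(Z;F)=0$. They expected an additional term when $\dim Y$ is odd.

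To my knowledge, acyclicity has been weakened only for special ends:

- Hassell [Ha] treats the case where $Z$ is a point.
- Albin–Rochon–Sher [ARS2] and Vertman [Ve] treat the case where $Y$ is a point, under the Witt condition $H^{\dim Z/2}(Z;F)=0$.
- Müller–Rochon [MR1], after Pfaff [Pf], treat odd-dimensional hyperbolic manifolds with strongly acyclic homogeneous bundles.
- Müller–Rochon [MR2] treat certain quotients associated with $\mathrm{SL}_2$ over number fields, where $Y$ is a flat torus of dimension at least two. They leave open the defect when $Y$ is a circle.

Theorem A gives one formula for every fibration and every flat bundle. It allows the continuous spectrum to reach zero.

### 1.2 Setting

Let $\bar M$ be a compact $m$-manifold whose boundary is a bundle $\phi:H\to Y$ with fiber $Z$. Put $h=\dim Y$ and $v=\dim Z$. If $H$ is disconnected, work componentwise. Let $M=\bar M\cup([0,\infty)_r\times H)$ have a Riemannian metric which on the end is exactly
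$$dr^2+\phi^*g_Y+e^{-2r}g_Z,$$
where $\phi^*g_Y+g_Z$ is a submersion metric.

Let $F$ be a real or complex flat bundle, identified on the end with the pull-back of $F|_H$. Fix a metric on $F|_H$ and a self-adjoint endomorphism $W$ whose eigenvalues are constant and differ by integers. We require the subbundles $\bigoplus_{w\le w_0}\ker(W-w)$ to be flat. The metric of $F$ on the end is
$$|f|_r=|\sigma(e^{-r})e^{rW}f|,\qquad \sigma(x)=1+O(x^2),$$
where $\sigma(x)$, $0\le x\le1$, is a smooth family of automorphisms. The choice $W=0$ is always allowed and includes the even bundle metrics of [ARS1]. Nonzero $W$ includes the homogeneous metrics of [MR1, MR2].

**Analytic torsion.** For a function $\theta(t)$, continue $\int_0^1t^{z-1}\theta\,dt$ and $\int_1^\infty t^{z-1}\theta\,dt$ meromorphically, add them, and divide by $\Gamma(z)$. Let $\mathcal T[\theta]$ be half the derivative of the result at $z=0$.

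Let $N$ be the degree operator, $D=d+d^*$ and $\Delta=D^2$. Let $\theta_M(t)$ be the constant term of $\operatorname{Str}(\mathbf 1_{r\le\rho}Ne^{-t\Delta})$ as $\rho\to\infty$. As in [Ha, ARS1], set
$$\log T(M,F)=\mathcal T[\theta_M].$$

**The complex at infinity.** Put $V=N_Z-v/2+W$, where $N_Z$ is the vertical degree. Its eigenvalues are called *weights*, and an operator has weight $k$ if it raises $V$ by $k$. Then
$$d_H=d_Z+d_0+d_-,$$
with terms of weight $1$, $0$ and $\le-1$; compare [BL, §III]. Here $d_Z$ is the fiberwise differential of the associated graded flat bundle. The operator $d_0$ is the horizontal differential plus a vertical term of order zero. The operator $d_-$ has order zero and horizontal degree at most two.

Let $\Pi$ project onto the kernel of $D_Z=d_Z+d_Z^*$. Then $d_\infty=\Pi d_0\Pi$ defines an elliptic complex on $Y$, which we grade by total degree. Let $\Delta_a$ be its Laplacian in weight $a$, and put
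$$E_a=\ker\Delta_a,\qquad E=\bigoplus_aE_a,\qquad\chi_a=\chi(E_a).$$
If $W=0$ and $a=k-v/2$, then $\Delta_a$ is the Hodge Laplacian of $Y$ with coefficients in the flat bundle $H^k(Z;F)$, with degrees shifted by $k$.

**Volume elements.** Let $\Omega_{\le a}$ consist of the $\omega\in\Omega(H;F)$ for which $\omega$ and $d_H\omega$ contain only weights $\le a$. Let $IH_{\le a}$ be the cohomology of the forms on $\bar M$ restricting to $\Omega_{\le a}$. Define $\Omega_{<a}$ and $IH_{<a}$ likewise. These groups interpolate between $H^*(\bar M,H;F)$ and $H^*(\bar M;F)$.

In §4 we show that $H^*(\Omega_{\le a}/\Omega_{<a})=E_a$. This gives exact sequences
$$\cdots\to IH^q_{<a}\to IH^q_{\le a}\to E_a^q\to IH^{q+1}_{<a}\to\cdots.\tag{1.2}$$
Let $L\subset E_0$ be the image of $IH_{\le0}$, and let $\mathcal H_2$ be the space of $L^2$ harmonic forms on $M$. We also show that, for $a=0$, (1.2) breaks into
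$$0\to L^\perp[-1]\to IH_{<0}\to\mathcal H_2\to0,\qquad 0\to\mathcal H_2\to IH_{\le0}\to L\to0.\tag{1.3}$$
Orthonormal bases of $\mathcal H_2$, $L$, $L^\perp$ and the $E_a$ therefore determine, up to scalars of modulus one,
$$\mu_{\rm rel}\in\det H^*(\bar M,H;F),\quad\mu_H\in\det H^*(H;F),\quad\mu_{\rm abs}=\mu_{\rm rel}\otimes\mu_H\in\det H^*(\bar M;F).$$
Here $\det C=\bigotimes_q(\det C^q)^{(-1)^q}$, and we use the usual associative isomorphisms of determinant lines. As in [ARS1], $\tau(\,\cdot\,;\mu)$ is the reciprocal of the Reidemeister norm of $\mu$.

**The double.** Fix a smooth even function $\psi$ which is constant on $[-\frac12,\frac12]$ and equals $-|s|$ for $|s|\ge1$. For large $R$, join two copies of $\bar M$ by a neck $[-R,R]_s\times H$ with metrics
$$ds^2+\phi^*g_Y+e^{-2u}g_Z,\qquad|\sigma(e^{-u})e^{uW}f|,\tag{1.4}$$
where $u=R+\psi(s)$. Call this closed manifold $X_R$, and put $r=R-|s|$ on its neck. Each half agrees with $M$ on $r\le R-1$.

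Restriction to the half $s\le0$ identifies the reflection-symmetric cohomology with $H^*(\bar M;F)$ and the antisymmetric cohomology with $H^*(\bar M,H;F)$. Put
$$\mu=\mu_{\rm abs}\otimes\mu_{\rm rel},\qquad\|\mu\|_R=\|\mu\|_{L^2}/T(X_R,F).$$
Thus $\|\cdot\|_R$ is the Ray–Singer metric of $X_R$.

### 1.3 The result

For $a\ne0$ define
$$\Xi_a=\mathcal T\Big[\operatorname{erf}(a\sqrt t)\,\operatorname{Str}\big((N+\tfrac12)e^{-t\Delta_a}\big)\Big].$$

**Theorem A.** *For every flat bundle $F$, the torsion $T(M,F)$ and the limit below exist, and*
$$\log T(M,F)=-\frac12\lim_{R\to\infty}\log\|\mu\|_R+\Big(\frac{\chi(\bar M,H;F)}2-\frac{\chi_0}4\Big)\log2-\frac12\sum_{a\ne0}\Xi_a.\tag{1.5}$$
*Suppose that $m$ is odd and $F$ is unimodular, or that $m$ is arbitrary and the metric on $\det F$ is flat. Then*
$$\boxed{\ \log T(M,F)=\log\tau(\bar M,H;\mu_{\rm rel})+\frac12\log\tau(H;\mu_H)-\frac{\chi_0}4\log2-\frac12\sum_{a\ne0}\Xi_a\ }\tag{1.6}$$

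For non-unimodular $F$, the norm in (1.5) is given by the Bismut–Zhang theorem on the closed manifold $X_R$. It is independent of $R$ when $m$ is odd.

**Corollary B.** *Under the hypotheses of (1.6), if $W=0$ and $H^*(Z;F)=0$, then (1.1) holds for every base $Y$. In particular, there is no additional term when $\dim Y$ is odd.*

Indeed, $\Pi=0$ in this case. The theorem of [ARS1] also permits even perturbations of the Riemannian metric. Lemma 10.1 there reduces these to the exact metric above, so that theorem is recovered in full. In the new cases we treat only the exact Riemannian metric.

**Examples.** The integrals (6.1) below give
$$\Xi_a=\operatorname{sgn}(a)\log(2|a|)\sum_q(-1)^q(q+\tfrac12)\dim E_a^q+\sum_q(-1)^qq\sum_{0<\lambda\in\operatorname{spec}\Delta_a^q}\operatorname{arsinh}\frac a{\sqrt\lambda},$$
where the last sum is regularized by $\mathcal T$.

1. Let $Y$ be a point, $M$ oriented and odd-dimensional, and $F$ unitary and Witt. Then
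$$\tfrac12\sum\Xi_a=\tfrac14\sum_{q\ne v/2}(-1)^q\dim H^q(Z;F)\,|v-2q|\log|v-2q|.$$
This is Vertman's constant [Ve]. The arXiv version of [ARS2] has the same sum together with a multiple of $\log2$, which occurs neither in [Ve] nor here.

2. For $\mathrm{Sym}^{2\ell}$ on a hyperbolic 3-manifold, put $\lambda_k=2(\ell-k)(\ell+k+1)$. Each cusp contributes to $\frac12\sum\Xi_a$ the amount
$$\log(2\ell+2)+\frac12\sum_{k=-\ell}^{\ell-1}\Big(\operatorname{arsinh}\frac{k+1}{\sqrt{\lambda_k}}-\operatorname{arsinh}\frac k{\sqrt{\lambda_k}}\Big).$$
This equals $-\log b(\ell)$ in the notation of [MR1, §1].

3. For trivial $F$ on the product of a circle of length $4\pi y$ and a hyperbolic surface with one cusp,
$$\tfrac12\sum\Xi_a=2y(\gamma+\log y)+2\sum_{n\ge1}\Big(\operatorname{arsinh}\frac yn-\frac yn\Big),$$
where $\gamma$ is Euler's constant. So the defect depends on the metric of the base.

**Method.** Stretching the double is the strategy of [Ha, ARS1]. We control small times by a cancellation of Patodi's type [Pa], which replaces the parity assumption. For large times we compute the determinant line of the small-eigenvalue complex, without finding its individual eigenvalues. The Hodge theory in §4 is modeled on [HHM], and the interval operator in §5 on [HMM].

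Throughout, $C,c,K,\delta$ are positive constants independent of $R$ and $t$, and $\langle t\rangle=t+t^{-1}$.

## 2. Local estimates

### 2.1 The operator

Consider (1.4) for any function $u\ge0$ whose derivatives of positive order obey fixed bounds. The end of $M$ is the case $u=s=r$. All estimates are uniform in $u$.

Multiplication by $\sigma(e^{-u})e^{uV}$ is an isometry onto the $L^2$ space of the fixed product metric. We make all estimates in this *unitary gauge*. With $c_0=ds\wedge-\,\partial_s\lrcorner$, $\hat c_0=ds\wedge+\,\partial_s\lrcorner$ and $D_0=d_0+d_0^*$, we have
$$D=c_0\partial_s-u'\hat c_0V+D_0+e^uD_Z+e^{-u}B.\tag{2.1}$$
Here $B$ is a bundle endomorphism depending smoothly on $(e^{-u},u')$.

On the range of $\Pi$ put $D^\flat=c_0\partial_s-u'\hat c_0V+\Pi D_0\Pi$. In weight $a$ its square is
$$\Delta^\flat=\Delta_a-\partial_s^2+a^2u'^2\pm au'',\tag{2.2}$$
with the minus sign on forms containing $ds$.

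Choose a local orthonormal frame of $TY$, and define $c_j,\hat c_j$ for $1\le j\le h$ in the same way. Every operator is uniquely a sum $\sum_Ic_IX_I$, where $c_I$ runs over the monomials in these $2h+2$ generators and $X_I$ supercommutes with the generators. Give $c_0,\hat c_0$ *size* $3/8$ and the other generators size $1/4$. Write $|I|$ for the total size of $c_I$. The monomials in $B$ have size at most $1/2$.

The first three terms of (2.1) have the form
$$D_1=\sum_{j=0}^h\big(c_j(\nabla_j+\Gamma_j)+\hat c_jb_j\big)+b.$$
Here $\nabla_0=\partial_s$, and the other $\nabla_j$ are the components of the unitary horizontal connection on fiberwise forms [BL, §III]. The $\Gamma_j$ are the Levi-Civita coefficients of $Y$, quadratic in the generators of $Y$, and $\Gamma_0=0$. The $b_j$ are even, and $b$ is odd, as endomorphisms of $\Lambda T^*Z\otimes F$.

Put $\square=\sum\nabla_j^*\nabla_j+e^{2u}D_Z^2$ and $\|\omega\|_1^2=\langle(1+\square)\omega,\omega\rangle$. Say that $P$ has *first order* if
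$$|\langle P\omega,\omega'\rangle|\le C(\|\omega\|_1\|\omega'\|+\|\omega\|\|\omega'\|_1).$$

**Lemma 2.1.** *The operator $\Delta-\square$ is a finite sum of terms $c_IP$ of the following types:*

- *$P$ is bounded and $|I|\le1$;*
- *$P$ has first order and $|I|\le1/2$;*
- *$e^uP$ is bounded and $|I|\le5/4$;*
- *$e^uP$ has first order and $|I|\le7/8$.*

*Proof.* By the Lichnerowicz formula, $D_1^2-\sum\nabla_j^*\nabla_j$ has three kinds of terms. There are first-order differential operators containing at most two generators of $Y$. There are bounded terms containing at most four generators of $Y$. The remaining terms are bounded and contain at most two generators of any kind. All are of the first two types, since $D_Z$ is elliptic and $u\ge0$.

The anticommutator $\{D_1,e^uD_Z\}$ is a sum of terms $c_Ie^uQ$ with at most one generator. Each $Q$ is a vertical first-order operator, and is a multiple of $D_Z$ or a supercommutator with $D_Z$. Hence $\Pi Q\Pi=0$, and
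$$|\langle Q\omega,\omega'\rangle|\le\|Q\Pi^\perp\omega\|\|\omega'\|+\|\omega\|\|Q^*\Pi^\perp\omega'\|\le C(\|D_Z\omega\|\|\omega'\|+\|\omega\|\|D_Z\omega'\|).$$
So these terms are of the second type. The terms containing $B$ are of the last two types, as one sees by adding sizes. ∎

After patching over $Y$, the lemma gives
$$\|\omega\|_1\le C(\|D\omega\|+\|\omega\|).\tag{2.3}$$
Let $\mathcal I$ be an $s$-interval and $\mathcal I^+$ its unit neighborhood. Apply (2.3) to a cutoff of $e^{-u}\omega$. We have $\Pi D-D^\flat\Pi=[\Pi,D_0]\Pi^\perp+e^{-u}\Pi B$, and $[\Pi,D_0]$ is bounded. Therefore
$$\|\Pi^\perp\omega\|_{\mathcal I}+\|\Pi D\omega-D^\flat\Pi\omega\|_{\mathcal I}\le C\big(\|e^{-u}D\omega\|_{\mathcal I^+}+\|e^{-u}\omega\|_{\mathcal I^+}\big).\tag{2.4}$$

### 2.2 Heat traces

Let $U$ be a copy of $\bar M$, or the preimage of a subset of $[s_0,s_0+1]\times Y$.

**Lemma 2.2.** *The following estimates hold in trace norm. The first two also hold for $\Delta^\flat$.*

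1. $\mathbf 1_Ue^{-t\Delta}=O(\langle t\rangle^K)$.
2. *If $D$ and $D'$ agree within distance $\ell$ of $U$, then* $\mathbf 1_U(e^{-t\Delta}-e^{-t\Delta'})\mathbf 1_U=O(\langle t\rangle^Ke^{-\ell^2/8t})$.
3. *On $\mathbb R\times H$,* $\mathbf 1_U(e^{-t\Delta}-e^{-t\Delta^\flat}\Pi)\mathbf 1_U=O(\langle t\rangle^Ke^{-\inf u/2})$.

*Proof.* Put $G=(D-i)^{-1}$. Let $\varphi$ be a cutoff near $U$, depending only on $s$ along the neck. By (2.3), $\varphi G$ is uniformly bounded into $H^1$ of a fixed compact manifold. Its singular values are thus $O(n^{-1/m})$.

If $\varphi_1=1$ on the support of $\varphi$, then
$$\varphi G^k=\varphi_1G(\varphi G^{k-1}+[D,\varphi]G^k).$$
By induction, $\varphi G^{2m}$ has singular values $O(n^{-2})$. So those of $\mathbf 1_Ue^{-t\Delta}$ are $O(\langle t\rangle^mn^{-2})$, which proves (1).

It follows that if a difference in (2) or (3) has operator norm $\eta$, then its trace norm is $O(\langle t\rangle^m\sqrt\eta)$. Finite propagation speed [CGT] gives $\eta\le2e^{-\ell^2/4t}$ in (2).

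For (3), estimate (2.4) gives
$$\|(D-i)^{-1}-(D^\flat-i)^{-1}\Pi\|\le Ce^{-\inf u}.$$
The unitaries $1+2i(D-i)^{-1}$ and $1+2i(D^\flat-i)^{-1}\Pi$ therefore have $n$-th powers differing by $O(|n|e^{-\inf u})$. As a function of $(x+i)/(x-i)$ on the circle, $e^{-tx^2}$ has $C^3$ norm $O(\langle t\rangle^K)$. Its Fourier series gives $\eta\le C\langle t\rangle^Ke^{-\inf u}$. ∎

At height $r$ in $M$ or $X_R$, we can modify $u$ beyond distance $r/2$ so that $u\ge r/2-C$ everywhere. The local heat operator there consequently differs from that of $\Delta^\flat$ by
$$O\big(\langle t\rangle^K(e^{-cr}+e^{-cr^2/t})\big)\tag{2.5}$$
in trace norm.

For $u'=\pm1$, the supertrace of $Ne^{-t\Delta^\flat}$ per unit length is
$$w(t)=-(4\pi t)^{-1/2}\sum_a\chi_ae^{-ta^2}.$$
Hence $\theta_M=\lim_{\rho\to\infty}\big(\operatorname{Str}(\mathbf 1_{r\le\rho}Ne^{-t\Delta})-\rho w\big)$ exists and is $O(\langle t\rangle^K)$. For $u'=\psi'$ on the whole line, define similarly
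$$\theta^\flat=\lim_{\rho\to\infty}\big(\operatorname{Str}(\mathbf 1_{|s|\le\rho}Ne^{-t\Delta^\flat})-2\rho w\big).$$

Let $\theta_R=\operatorname{Str}(Ne^{-t\Delta})$ on $X_R$. Compare with $M$ on $r\le R/2$ and with $\Delta^\flat$ on $r\ge R/2$. This gives
$$\theta_R=2\theta_M+\theta^\flat+2Rw+O\big(R\langle t\rangle^K(e^{-cR}+e^{-cR^2/t})\big).\tag{2.6}$$

### 2.3 Cancellation along the base

Put $\nu_0=\frac12-\frac1{8m}\ge\frac38$.

**Lemma 2.3.** *Let $\alpha$ be a uniformly bounded even endomorphism of $\Lambda T^*Z\otimes F$, supported in $|s|\le1$. If $t\le1$ and $e^{-R}\le t^{\nu_0}$, then $|\operatorname{Str}(\alpha e^{-t\Delta})|\le Ct^{1/8}$ on $X_R$.*

*Proof.* We may assume that $t$ is small. Use a partition of unity on $Y$ and Lemma 2.2(2) to transplant the problem to $S^1\times\mathbb T^h\times Z$, with $|u-R|\le C$. The fiber data are extended by pull-back along a map from $\mathbb T^h$ to the chart which is the identity near the support. The base now has a global orthonormal frame.

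Put $G=(1+t\square)^{-1/2}$ and $Q=tG(\Delta-\square)G=\sum c_IQ_I$. Since $e^{-u}\le Ct^{3/8}$, Lemma 2.1 gives
$$\|Q_I\|\le Ct^{\max(|I|,1/2)}.$$
On the contour $|\arg(z+1)|=\pi/4$, the operator $S_z=(1+t\square)(t\square-z)^{-1}$ is uniformly bounded and commutes with the generators. Moreover,
$$(t\Delta-z)^{-1}=G\Sigma G,\qquad\Sigma=\sum_{k\ge0}S_z(-QS_z)^k.$$
Size is subadditive under products, so the $I$-components of the terms with $k\le h+1$ are $O(t^{|I|})$. The remaining sum is $O(t^{(h+2)/2})$, and the largest size is $h/2+3/4$. Thus $\|\Sigma_I\|\le Ct^{|I|}$ for all $I$.

Only the monomial containing all generators has nonzero supertrace. Write $e^{-t\Delta}$ as a constant times $\int e^{-z}(t\Delta-z)^{-m}dz$. Hölder's inequality for Schatten norms gives
$$|\operatorname{Str}(\alpha e^{-t\Delta})|\le Ct^{h/2+3/4}\operatorname{Tr}(1+t\square)^{-m}.$$

Take $\lambda\ge1$ and a unit vector in the spectral subspace $\square\le\lambda$. Its base derivatives have squared norm $O(\lambda)$, and its vertical derivatives have squared norm $O(1+e^{-2R}\lambda)$. Comparison with a product Laplacian bounds the dimension of this subspace by $C\lambda^{(h+1)/2}(1+e^{-2R}\lambda)^{v/2}$. Hence
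$$\operatorname{Tr}(1+t\square)^{-m}\le Ct^{-(h+1)/2}(1+e^{-2R}/t)^{v/2}\le Ct^{-(h+1)/2-1/8}.\qquad∎$$

## 3. Small time

Suppose that $\theta=O(\langle t\rangle^K)$, that $2t\Phi'=\theta$, and that
$$\begin{aligned}\Phi(t)&=[\Phi]_0+q_0(\log t+\gamma)+\textstyle\sum_{\rm finite}c_{pk}t^{-p}\log^kt+O(t^\delta),&&t\to0\quad(p>0),\\ \Phi(t)&=[\Phi]_\infty+q_\infty(\log t+\gamma)+O(t^{-\delta}),&&t\to\infty.\end{aligned}\tag{3.1}$$
Integration by parts shows that the two Mellin integrals of $\theta$ add up to
$$2(q_0-q_\infty)(z^{-1}-\gamma)+2([\Phi]_\infty-[\Phi]_0)+O(z).$$
Therefore $\mathcal T[\theta]$ exists and
$$\mathcal T[\theta]=[\Phi]_\infty-[\Phi]_0.\tag{3.2}$$

On $X_R$ define
$$\Phi_R(t)=\log\|\mu\|_{L^2}+\tfrac12\theta_R(\infty)(\log t+\gamma)-\frac12\int_t^\infty\big(\theta_R(t')-\theta_R(\infty)\big)\frac{dt'}{t'}.$$
Then $2t\Phi_R'=\theta_R$ and $[\Phi_R]_0=\log\|\mu\|_R$.

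We use the standard variation formulas on closed manifolds [RS, BZ]. If the $L^2$ product has $R$-derivative $2\langle\alpha_R\cdot,\cdot\rangle$, and $A_R(t)=\operatorname{Str}(\alpha_Re^{-t\Delta})$, then $\partial_R\theta_R=2t\partial_tA_R$ and $\partial_R\log\|\mu\|_{L^2}=A_R(\infty)$. Thus
$$\partial_R\Phi_R(t)=A_R(t).\tag{3.3}$$

Fix a smooth odd function $\xi$ which vanishes near $0$ and equals $1$ for $s\ge1/4$. Identify $X_R$ with $X_{R+\varepsilon}$ by $s\mapsto s+\varepsilon\xi(s)$. With $N_s$ the degree in $ds$, this gives
$$\alpha_R=(1+\psi'\xi)\big(V+O(e^{-2R})\big)+\xi'(\tfrac12-N_s).$$

Lemma 2.3 applies to the first summand. The second is supported where the metric is a product. By Lemma 2.2(2) and the McKean–Singer formula on $H$, it contributes $2(4\pi t)^{-1/2}\chi(H;F)+O(e^{-c/t})$. So
$$A_R(t)=\chi(H;F)(\pi t)^{-1/2}+O(t^{1/8})\qquad(t\le1,\ e^{-R}\le t^{\nu_0}).\tag{3.4}$$

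By (2.5) with $r=R$, $A_R(t)$ converges to a limit $A(t)$, with the error stated there. This limit also satisfies (3.4). By (3.3), the limit
$$\Phi(t)=\lim_{R\to\infty}\big(\Phi_R(t)-RA(t)\big)$$
exists. Integrating (2.6) over compact $t$-intervals yields
$$tA'=w,\qquad2t\Phi'=2\theta_M+\theta^\flat.\tag{3.5}$$
Equation (3.4) fixes the constant of integration:
$$A(t)=\sum_a\chi_a\big((\pi t)^{-1/2}e^{-ta^2}+a\operatorname{erf}(a\sqrt t)\big).\tag{3.6}$$

**Proposition 3.1.** *The function $\Phi$ has an expansion (3.1) at $0$, and $[\Phi]_0=\lim_{R\to\infty}\log\|\mu\|_R$. In particular, this limit exists.*

*Proof.* Take an irrational $\nu\in(\nu_0,\frac12)$ and set $R=\nu\log(1/t)$. For $\rho\ge R$ we have $|A_\rho-A|\le C\min(t^{1/8},t^{-K}e^{-c\rho})$. Integrating in $\rho$ gives
$$\Phi(t)=\Phi_R(t)-R\chi(H;F)(\pi t)^{-1/2}+O(t^{1/9}).\tag{3.7}$$

Near $|s|\le1$ in $X_\rho$, multiply the base coordinates by $e^\rho$. By (2.1), $e^{-\rho}D$ is then uniformly elliptic with coefficients bounded in $C^\infty$. The ordinary local heat expansion gives, for $te^{2\rho}\le1$ and any $n>0$,
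$$A_\rho(t)=\sum_{-m\le j<n}\mathsf a_j(\rho)t^{j/2}+O\big(e^{m\rho}(te^{2\rho})^{n/2}\big).$$
The $\mathsf a_j$ are integrals of universal local expressions. By (2.1), each is an integer power of $e^\rho$ times a smooth function of $e^{-\rho}$.

Integrate from a fixed $R_0$ to $R$ to obtain
$$\Phi_R(t)=\Phi_{R_0}(t)+\sum_{j<n}\mathsf b_j(R)t^{j/2}+O\big(e^{mR}(te^{2R})^{n/2}\big),\qquad\mathsf b_j(R)\sim\beta_jR+\sum_{k\le k_j}\beta_{jk}e^{kR}.$$
This holds whenever $te^{2R}\le1$. In particular, $\log\|\mu\|_R=\log\|\mu\|_{R_0}+\mathsf b_0(R)$.

Since $\nu<1/2$, the remainder at $R=\nu\log(1/t)$ is $O(t)$ for large $n$. Thus (3.7) expresses $\Phi(t)$, up to $O(t^\delta)$, as a finite combination of the functions $t^{j/2-k\nu}$ and $t^{j/2}\log t$.

The terms with nonpositive exponent are determined by $\Phi$, so they cannot depend on $\nu$. The coefficient of $\log t$ is a constant minus $\nu\beta_0$, so $\beta_0=0$. For $k>0$, irrationality shows that the exponent $-k\nu$ comes only from $\beta_{0k}$, so $\beta_{0k}=0$. Hence $\mathsf b_0(R)\to\beta_{00}$. Finally, $j/2-k\nu=0$ only for $j=k=0$. Therefore $[\Phi]_0=\log\|\mu\|_{R_0}+\beta_{00}$. ∎

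## 4. Hodge theory

### 4.1 A finite-dimensional model of the boundary

**Lemma 4.1.** *There are a differential $\partial$ on $E$, chain maps $\iota:E\to\Omega(H;F)$ and $p:\Omega(H;F)\to E$, and a homotopy $\mathsf h$, all bounded in $L^2$, such that*
$$p\iota=1,\qquad1-\iota p=d_H\mathsf h+\mathsf hd_H.$$
*The operator $\mathsf h$ has weight $\le0$, and $\partial$ has weight $\le-1$. Modulo weight $\le-1$, $\iota$ is the inclusion and $p$ is the orthogonal projection.*

*Proof.* We use the homological perturbation lemma [Gu]. Suppose that $(\iota,p,\mathsf h)$ is a contraction with $\mathsf h^2=\mathsf h\iota=p\mathsf h=0$. If the differential is perturbed by $\epsilon$, with $\mathsf h\epsilon$ nilpotent, then
$$\iota'=\sum_k(-\mathsf h\epsilon)^k\iota,\qquad p'=\sum_kp(-\epsilon\mathsf h)^k,\qquad\mathsf h'=\sum_k(-\mathsf h\epsilon)^k\mathsf h$$
is again a contraction. The differential of the small complex changes by $p\epsilon\iota'$.

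First take the fiberwise Hodge contraction, with $\mathsf h=d_Z^*D_Z^{-2}\Pi^\perp$ of weight $-1$, and take $\epsilon=d_0+d_-$. The series terminate for reasons of weight. By the side conditions, $\mathsf h\epsilon$ and $\epsilon\mathsf h$ can be replaced in them by $\{\epsilon,\mathsf h\}$. This anticommutator and $[\epsilon,\Pi]$ are smooth families of bounded fiber operators. So the new maps are bounded, and the new differential is $d_\infty$ plus a bounded operator of weight $\le-1$.

Apply the lemma again to this perturbation and the Hodge contraction of $d_\infty$, which has weight zero. Then compose the two contractions. ∎

Projection to the fiberwise harmonic part of weight $a$ maps $\Omega_{\le a}/\Omega_{<a}$ onto the weight $a$ complex of $d_\infty$. Its kernel is an extension of
$$\{\text{weight }a-1\}/\ker d_Z\quad\text{by}\quad\{\text{weight }a\}\cap\operatorname{im}d_Z,$$
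with connecting isomorphism $d_Z$, and so is acyclic. This proves (1.2). By induction on $a$, it also shows that $\iota:E_{\le a}\to\Omega_{\le a}$ is a quasi-isomorphism.

Let $\mathcal A$ be the complex of smooth forms on $M$ which, for large $r$, are the pull-back of some $\iota\mathbf e$. Call $\mathbf e\in E$ the *tail*. The subcomplexes $\mathcal A_{\le a}$ and $\mathcal A_{<a}$, with tails in $E_{\le a}$ and $E_{<a}$, compute $IH_{\le a}$ and $IH_{<a}$ by the five lemma. For $\mathbf e\in E_a$, the pull-back of $\iota\mathbf e$ in the unitary gauge is
$$e^{au}\big(\mathbf e+O(e^{-u})\big).\tag{4.1}$$

Fix $0<\beta\le1/4$ such that no $a^2+\Delta_a$ has spectrum in $(0,\beta^2]$. Extend $r$ smoothly to $M$, and let $\mathcal C_b=\{\omega:\omega,d\omega\in e^{br}L^2\}$.

**Lemma 4.2.** *The inclusions $\mathcal A_{<0}\subset\mathcal C_{-\beta}$ and $\mathcal A_{\le0}\subset\mathcal C_\beta$ are quasi-isomorphisms.*

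*Proof.* By the de Rham theorem on the compact part and the five lemma, it suffices to compare $E_{<b}$ with $\mathcal C_b$ on the end, for $b=\pm\beta$. The operators of Lemma 4.1 are independent of $r$ and have nonpositive weight. Applied on each slice, they are therefore bounded on the weighted spaces. They contract the complex on the end to $E$-valued forms on the half-line.

Filter this last complex by weight. The graded pieces are $E_a$ tensored with the complex of $\partial_r$ on $L^2(e^{2(a-b)r}dr)$. This derivative is onto: integrate from $0$ if $a<b$, and from $\infty$ if $a>b$. Its kernel consists of the constants if $a<b$, and is zero otherwise. ∎

### 4.2 Extended harmonic forms

Put $\mathbb E=E_0\oplus dr\wedge E_0$ and $\mathcal K=\{\kappa\in e^{\beta r}L^2:D\kappa=0\}$. Fix a cutoff $\varphi(r)$ equal to $0$ for $r\le1$ and to $1$ for $r\ge2$.

For a function $f(s)$ with values in $E\oplus ds\wedge E$, set
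$$Jf=f-e^{-u}D_Z^{-1}\Pi^\perp D_0f.$$
This preserves degrees, because $\Pi^\perp d_0\Pi$ maps into $\operatorname{im}d_Z$ and $\Pi^\perp d_0^*\Pi$ maps into $\operatorname{im}d_Z^*$. By (2.1),
$$DJf=D^\flat f+O\big(e^{-u}(|f|+|f'|)\big).\tag{4.2}$$

**Proposition 4.3.** *The operator $D$ is Fredholm on $e^{\pm\beta r}L^2$. Every $\kappa\in\mathcal K$ is closed and coclosed, and equals a constant $\kappa_\infty\in\mathbb E$ modulo $e^{-\beta r}L^2$. These constants form the space*
$$\mathbb L=L\oplus dr\wedge L^\perp.$$
*The sequences (1.3) are exact, where $IH_{<0}\to\mathcal H_2$ is orthogonal projection.*

*Proof.* **Fredholm property.** For $u'=1$ we have $D^\flat=c_0(\partial_r+Q)$. Here $Q$ is self-adjoint, $Q^2=a^2+\Delta_a$ in weight $a$, and $\ker Q=\mathbb E$. So $D^\flat$ is invertible on $e^{\pm\beta r}L^2$ of the line. Summing (2.4) over unit intervals gives
$$\|e^{br}\omega\|\le C\big(\|e^{br}D\omega\|+\|e^{(b-1)r}\omega\|\big),\qquad b=\pm\beta.$$
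The last term is compact relative to the graph norm. The two mutually adjoint operators $e^{br}De^{-br}$ thus have closed range and finite-dimensional kernel, so they are Fredholm.

**Limits.** Suppose that $\eta\in e^{\beta r}L^2$ and $D\eta\in e^{-\beta r}L^2$. By (2.4), both $\Pi^\perp\eta$ and $D^\flat\Pi\eta$ lie in $e^{-\beta r}L^2$. Solving the ordinary differential equation gives $\eta_\infty\in\mathbb E$ with $\eta-\varphi J\eta_\infty\in e^{-\beta r}\operatorname{dom}D$.

Apply (4.2) to the homogeneous parts of $\eta_\infty$. It shows that $d\eta$ and $d^*\eta$ both lie in $e^{-\beta r}L^2$. If $D\eta$ is closed, then so is $d^*\eta$, and integration by parts gives $d^*\eta=0$. In particular, elements of $\mathcal K$ are closed and coclosed, and $\mathcal H_2=\{\kappa\in\mathcal K:\kappa_\infty=0\}$.

**The space of limits.** Write $\kappa_\infty=\mathbf e+dr\wedge\mathbf e'$. Suppose that the tail of $\omega\in\mathcal A_{\le0}$ has weight-zero part $\mathbf e_\omega$. Integration by parts and (4.1) give
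$$\langle d\omega,\kappa\rangle=\langle\mathbf e_\omega,\mathbf e'\rangle.\tag{4.3}$$
Taking $\omega$ closed shows that $\mathbf e'\perp L$.

By Lemma 4.2, $\kappa=\omega+d\eta$ with $\omega\in\mathcal A_{\le0}$ closed and $\eta\in\mathcal C_\beta$. Apply $p$ on slices and take the tangential part of weight zero. Since $\partial$ lowers weights, the contribution of $d\eta$ lies in $e^{(\beta-1)r}L^2$. Hence $\mathbf e=\mathbf e_\omega\in L$. So all limits lie in $\mathbb L$.

For $\mathbf l\in\mathbb E$, Green's formula gives $\langle D\varphi J\mathbf l,\kappa\rangle=\langle c_0\mathbf l,\kappa_\infty\rangle$. If this vanishes for all $\kappa\in\mathcal K$, the Fredholm property gives $D\varphi J\mathbf l=D\eta$ with $\eta\in e^{-\beta r}L^2$. Then $\mathbf l$ is itself a limit. The space of limits therefore has dimension at least $\frac12\dim\mathbb E=\dim\mathbb L$, and so equals $\mathbb L$.

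**Exactness.** The projection $IH_{<0}=H^*(\mathcal C_{-\beta})\to\mathcal H_2$ is onto because $\mathcal H_2\subset\mathcal C_{-\beta}$. A form in $\mathcal C_{-\beta}$ which is exact in $\mathcal C_\beta$ is orthogonal to $\mathcal H_2$, by integration by parts.

Conversely, let $\omega\in\mathcal C_{-\beta}$ be closed and orthogonal to $\mathcal H_2$. The Fredholm property gives $\omega=D\eta$ with $\eta\in e^{\beta r}L^2$. As shown above, $d^*\eta=0$, so $\omega=d\eta$. The projection thus has the same kernel as $IH_{<0}\to IH_{\le0}$. Now (1.3) follows from (1.2). ∎

Choose $\kappa_{\mathbf l}\in\mathcal K$ with limit $\mathbf l$, depending linearly on $\mathbf l\in\mathbb L$ and preserving degrees.

## 5. Large time

### 5.1 The low spectrum of the double

In this section $D^\flat$ is the operator with $u'=\psi'$. By (2.2), its $L^2$ kernel is spanned by
$$e^{a\psi}\mathbf e\quad(a>0),\qquad e^{-a\psi}ds\wedge\mathbf e\quad(a<0),\qquad\mathbf e\in E_a.$$
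On the orthogonal complement of the $\mathbb E$-valued functions, it has closed range. For $a\ne0$ put
$$\varrho_a=\int_{\mathbb R}e^{2|a|\psi}\,ds.$$

Let $D^0=c_0\partial_s$ on $L^2([-R,R];\mathbb E)$, with boundary conditions $f(\pm R)\in\mathbb L$. This operator is self-adjoint with kernel $\mathbb L$. In degree $q$, its square has the positive eigenvalues
$$(\pi n/2R)^2,\quad n\ge1,\quad\text{with multiplicity }\dim E_0^q+\dim E_0^{q-1}.\tag{5.1}$$

Extend $D^0$ by zero on the additional summand $\mathcal Z=\mathcal H_2\oplus\mathcal H_2\oplus\ker D^\flat$. Map the enlarged space to $L^2(X_R)$ by placing functions of $s$ on the neck and restricting the two elements of $\mathcal H_2$ to the two halves. Let $j$ be the restriction of this map to the spectral subspace $\mathfrak M=\{|D^0|\le R^{-7/8}\}$. It preserves degrees.

We have $\dim\mathfrak M=O(R^{1/8})$. Unit eigenfunctions on the interval have constant length $(2R)^{-1/2}$, and elements of $\mathcal Z$ decay exponentially. Therefore $j^*j=1+O(R^{-1/4})$.

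**Proposition 5.1.** *On $X_R$,*
$$\|(RD-i)^{-1}-j(RD^0-i)^{-1}j^*\|\le CR^{-\delta}.$$

*Proof.* **Approximate eigenvectors.** Let $f\in\mathfrak M$ be a unit eigenfunction on the interval, with eigenvalue $\lambda$. By (4.2),
$$D\varphi Jf=\lambda\varphi f+k_0f+k_1f',$$
where the coefficients $k_0,k_1$ are $O(e^{-r})$ and agree with those on $M$ for $r\le R-1$.

On each half, let $\mathbf l\in\mathbb L$ be the value of $f$ at $r=0$. The form $\kappa_{\mathbf l}-\varphi J\mathbf l$ decays exponentially, and $D$ maps it to $-k_0\mathbf l$. Cut these two forms off at $r=R/2$ and add them to $\varphi Jf$. Call the result $\tilde f$. Since $|f'|\le C|\lambda|R^{-1/2}$ and $|f-\mathbf l|\le Cr|\lambda|R^{-1/2}$, we obtain
$$\|\tilde f-jf\|\le CR^{-1/2},\qquad\|(D-\lambda)\tilde f\|\le C(|\lambda|R^{-1/2}+e^{-cR}).\tag{5.2}$$

For $f\in\mathcal H_2$ use a cutoff at $r=R/2$, and for $f\in\ker D^\flat$ use $\tilde f=\varphi Jf$. In these cases both errors are $O(e^{-cR})$. Summing over an eigenbasis of $\mathfrak M$ gives
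$$(RD-i)^{-1}j-j(RD^0-i)^{-1}=O(R^{-1/4}).\tag{5.3}$$

**Completeness.** Suppose that $\|\omega\|\le1$ and $\|D\omega\|\le1/R$. We show that $\omega$ is within $O(R^{-\delta})$ of $j\mathfrak M$.

On $r\ge\log R$, estimate (2.4) gives $\|\Pi^\perp\omega\|+\|D^\flat\Pi\omega\|\le C/R$. Let $f$ be the $\mathbb E$-component of $\omega$ there. Then $\|f\|\le1$ and $\|f'\|\le C/R$, so $\sup|f|\le CR^{-1/2}$. Extend $f$ continuously by constants to $[-R,R]$.

On each half, cut $\omega$ off at $r=R/2$ and apply the Fredholm estimate on $e^{\beta r}L^2$. This gives a uniformly bounded $\kappa\in\mathcal K$ with
$$\|\omega-\kappa\|_{r\le\log R+1}\le CR^{\beta-1}.$$
On the slab $\log R\le r\le\log R+1$ we have $\kappa-\kappa_\infty=O(R^{-\beta})$ in $L^2$. Comparison with $f$ shows that $\kappa_\infty=O(R^{-\beta})$.

It follows that, on $r\le\log R+1$, the form $\omega$ is within $O(R^{-\beta}\sqrt{\log R})$ of $\kappa-\kappa_{\kappa_\infty}\in\mathcal H_2$. Also, $\omega$ has norm $O(R^{-\beta})$ on the slab.

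Cut $\Pi\omega-f$ off across the two slabs. Applying $D^\flat$ to the result gives a form of norm $O(R^{-\beta})$. So the result is within $O(R^{-\beta})$ of $\ker D^\flat$.

Finally, integration by parts bounds the coefficient of $f$ along a unit eigenfunction of $D^0$ with eigenvalue $\lambda\ne0$ by $C/(R|\lambda|)$. Thus $f$ is within $O(R^{-1/16})$ of $\mathfrak M$. This proves the claim.

Consequently $(1-jj^*)(RD+i)^{-1}=O(R^{-\delta})$. Take adjoints and use (5.3). ∎

Take imaginary parts in Proposition 5.1 and apply the min–max principle. In each degree, the ordered eigenvalues $\lambda_k$ of $\Delta$ and $\lambda_k^0$ of $(D^0)^2$ satisfy
$$\big|(1+R^2\lambda_k)^{-1}-(1+R^2\lambda_k^0)^{-1}\big|\le CR^{-\delta_1}\tag{5.4}$$
for a fixed $\delta_1\in(0,1/4]$. If the second list is finite, continue it by $+\infty$.

Let $\mathcal S$ be the subcomplex spanned by the eigenforms corresponding to $\lambda_k^0=0$, and let $P_{\mathcal S}$ be its orthogonal projection. All other eigenvalues are at least $cR^{-2}$. By (5.2) with $\lambda=0$, the eigenvalues on $\mathcal S$ are $O(e^{-cR})$. Also, $\mathcal S$ is within $O(e^{-cR})$ of the span of the $\tilde f$ with $f\in\ker D^0$.

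### 5.2 The determinant of the small complex

Let $\|\mu\|_{\mathcal S}$ be the norm induced by the $L^2$ metric of $\mathcal S$ through $\det H^*(X_R;F)\cong\det\mathcal S$.

**Proposition 5.2.**
$$\log\|\mu\|_{\mathcal S}=\chi(\bar M,H;F)\log2+\frac{\chi_0}2\log(2R)+\sum_{a\ne0}\chi_a\Big(|a|R+\frac12\log\varrho_a\Big)+O(R^{-1/2}).$$

*Proof.* We represent $\mu$ by a basis of a finite-dimensional complex of forms, and project that basis to $\mathcal S$. Below, $\mathbf e$ runs through homogeneous orthonormal bases.

Choose closed forms $\omega_k\in\mathcal A_{<0}$ projecting to an orthonormal basis $\kappa_k$ of $\mathcal H_2$. For $\mathbf e\in L$, choose a closed $\omega_{\mathbf e}\in\mathcal A_{\le0}$ whose tail has weight-zero part $\mathbf e$.

**Symmetric part.** By (1.3), these forms represent a basis of $IH_{\le0}$. Their span therefore has an acyclic complement $\mathcal N$ in $\mathcal A_{\le0}$. Since $\mathcal N$ is contractible, the projection onto it extends to a chain map $\mathcal A\to\mathcal N$. Let $\mathcal B^+$ be the kernel of this map.

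A basis of $\mathcal B^+$ consists of the forms already chosen and, for $\mathbf e\in E_a$ with $a>0$, forms $\omega_{\mathbf e}$ with tail in $\mathbf e+E_{\le0}$. The inclusion $\mathcal B^+\subset\mathcal A$ is a quasi-isomorphism at every filtration level $a\ge0$. So this basis represents $\mu_{\rm abs}$. For large $R$ these forms extend symmetrically to $X_R$.

**Antisymmetric part.** The $\omega_k$ and the forms $d(\varphi\iota\mathbf e)$, $\mathbf e\in L^\perp$, represent a basis of $IH_{<0}$. Let $\mathcal R$ be their span, extended symmetrically. Put $\zeta=-\xi$ and
$$\mathcal B^-=\zeta\mathcal R\oplus(d\zeta\wedge\iota E_{<0}).$$
This is a complex of antisymmetric forms, with an exact sequence
$$0\to E_{<0}[-1]\to\mathcal B^-\to IH_{<0}\to0.$$

Restriction to the first half maps the associated long exact sequence, up to signs, to that of
$$0\to\Omega_c(M;F)\to\mathcal A_{<0}\to E_{<0}\to0.$$
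Indeed, the connecting map of the latter sends a cycle $\mathbf e$ to $-d\zeta\wedge\iota\mathbf e$. Also, if $\zeta\omega+d\zeta\wedge\iota\mathbf e$ is closed, then $\omega$ has tail $\partial\mathbf e$, and the two forms differ by $d((1-\zeta)\iota\mathbf e)$. By the five lemma, $\mathcal B^-$ computes $H^*(\bar M,H;F)$, and its basis represents $\mu_{\rm rel}$.

**Projection.** Divide each basis form by the scale in this table.

| Basis form | Scale | Approximate unit vector in $\mathcal S$ |
|---|---|---|
| $\omega_k$ and $\zeta\omega_k$ | $\sqrt2$ | symmetric and antisymmetric extensions of $\kappa_k/\sqrt2$ |
| $\omega_{\mathbf e}$, $\mathbf e\in L$ | $\sqrt{2R}$ | symmetric extension of $\kappa_{\mathbf e}/\sqrt{2R}$ |
| $\zeta\,d(\varphi\iota\mathbf e)$, $\mathbf e\in L^\perp$ | $\sqrt{2/R}$ | antisymmetric extension of $\kappa_{dr\wedge\mathbf e}/\sqrt{2R}$ |
| $\omega_{\mathbf e}$, $\mathbf e\in E_a$, $a>0$ | $e^{aR}\varrho_a^{1/2}$ | $\varrho_a^{-1/2}e^{a\psi}\mathbf e$ |
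| $d\zeta\wedge\iota\mathbf e$, $\mathbf e\in E_a$, $a<0$ | $2e^{aR}\varrho_a^{-1/2}$ | $-\varrho_a^{-1/2}e^{-a\psi}ds\wedge\mathbf e$ |

By §5.1, the last column is within $O(e^{-cR})$ of a basis of $\mathcal S$. Its Gram matrix is $1+O(R^{-1/2})$. The matrix pairing it with the rescaled first column is also $1+O(R^{-1/2})$, for the following reasons:

- In row 1, $\omega_k$ decays exponentially and has harmonic projection $\kappa_k$.
- In rows 2 and 4, (4.1) shows that the rescaled form differs from the listed vector by $O(R^{-1/2})$ in $L^2$.
- In row 3, the form decays exponentially, and (4.3) gives its pairing with every $\kappa\in\mathcal K$ on each half.
- In row 5, the rescaled form is bounded and supported in $|s|\le1$. Use (4.1) and $\int\zeta'\,ds=-2$.

The rescaled forms have norm $O(\sqrt R)$, so the exponentially small errors do not affect these pairings.

Thus $P_{\mathcal S}:\mathcal B^+\oplus\mathcal B^-\to\mathcal S$ is an isomorphism of complexes inducing the identity on cohomology. Up to a factor $1+O(R^{-1/2})$, the norm $\|\mu\|_{\mathcal S}$ is the alternating product of the scales. Rows 3 and 5 have degree $\deg\mathbf e+1$. The formula follows from
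$$\chi(\bar M,H;F)=\chi(\mathcal H_2)-\chi(L^\perp)-\sum_{a<0}\chi_a.\qquad∎$$

### 5.3 The constant at infinity

**Proposition 5.3.** *The function $\Phi$ has an expansion (3.1) at infinity, with*
$$[\Phi]_\infty=\Big(\chi(\bar M,H;F)-\frac{\chi_0}2\Big)\log2+\frac12\sum_{a\ne0}\chi_a\log\varrho_a.$$

*Proof.* Given large $t$, define $R$ by $t=R^{2-\delta_1/8}$. By (2.5), (3.3) and (3.6),
$$\Phi(t)=\Phi_R(t)-R\sum_a|a|\chi_a-\chi_0R(\pi t)^{-1/2}+O(R^{-1}).\tag{5.5}$$

Let $\theta_R^\perp$ be the part of $\theta_R$ coming from $\mathcal S^\perp$. Let $n_{\mathcal S}=\operatorname{Str}(N|_{\mathcal S})$, which is independent of large $R$. Since $\int_t^\infty e^{-t'\lambda}dt'/t'=-\log(t\lambda)-\gamma+O(t\lambda)$, we have
$$\Phi_R(t)=\log\|\mu\|_{\mathcal S}+\frac{n_{\mathcal S}}2(\log t+\gamma)-\frac12\int_t^\infty\theta_R^\perp\frac{dt'}{t'}+O(e^{-cR}).\tag{5.6}$$

There are $O(R^{\delta_1/8})$ indices with $0<R^2\lambda_k^0\le R^{\delta_1/4}$. For these, (5.4) gives $R^2|\lambda_k-\lambda_k^0|\le CR^{-\delta_1/2}$. For all later indices it gives $R^2\lambda_k\ge\frac12R^{\delta_1/4}$. Moreover, $\operatorname{Tr}e^{-\Delta}\le CR$ by Lemma 2.2. Together with (5.1), these facts give, for $y\ge t/R^2$,
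$$\theta_R^\perp(R^2y)=\theta^0(y)+O(R^{-\delta_1/4}e^{-cy}),\qquad\theta^0(y)=-\chi_0\sum_{n\ge1}e^{-y\pi^2n^2/4}.$$

Poisson summation gives $\theta^0(y)=-\chi_0\big((\pi y)^{-1/2}-\frac12\big)+O(y)$ as $y\to0$. The numbers $(\pi n/2)^2$ have zeta determinant $4$, so $\mathcal T[\theta^0]=\chi_0\log2$. By (3.2),
$$-\frac12\int_y^\infty\theta^0\frac{dy'}{y'}=\chi_0\Big((\pi y)^{-1/2}+\frac14(\log y+\gamma)-\log2\Big)+O(y).$$

Insert this, with $y=t/R^2$, and Proposition 5.2 into (5.5) and (5.6). The terms in $R$, $Rt^{-1/2}$ and $\log R$ cancel. What remains is the stated constant, plus $(n_{\mathcal S}/2+\chi_0/4)(\log t+\gamma)+O(t^{-\delta})$. ∎

## 6. The neck, and the proof of Theorem A

We use two elementary identities:
$$\frac12\int_0^\infty e^{-tz}\operatorname{erf}(a\sqrt t)\frac{dt}t=\operatorname{arsinh}\frac a{\sqrt z}\quad(z>0),\qquad\mathcal T[\operatorname{erf}(a\sqrt t)]=\log(2a)\quad(a>0).\tag{6.1}$$
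The first follows by differentiating in $a$. For the second, the relevant zeta function is $-a^{-2z}\Gamma(z+\frac12)/\big(\sqrt\pi\,\Gamma(z+1)\big)$.

**Proposition 6.1.** $\displaystyle\mathcal T[\theta^\flat]=\sum_{a\ne0}\Big(\Xi_a+\frac12\chi_a\log\varrho_a\Big).$

*Proof.* Put $P_a=-\partial_s^2+a^2\psi'^2+a\psi''$ and $j_a(t)=\operatorname{Tr}\big(e^{-tP_a}-e^{-t(-\partial_s^2+a^2)}\big)$. By (2.2),
$$\theta^\flat=\sum_{a\ne0}\Big(\operatorname{Str}\big((N+\tfrac12)e^{-t\Delta_a}\big)(j_a-j_{-a})-\tfrac12\chi_a(j_a+j_{-a})\Big).\tag{6.2}$$

Let $k=\sqrt{z+a^2}$. Take the solution of $(P_a+z)f=0$ which equals $e^{-ks}$ for $s\ge1$. Let $\mathcal D_a(z)$ be its coefficient of $e^{-ks}$ for $s\le-1$. The Jost–Pais formula (see [Si]) identifies $\mathcal D_a(z)$ with the Fredholm determinant of $(P_a+z)(-\partial_s^2+a^2+z)^{-1}$. Thus, when $P_a+z$ is positive and invertible,
$$\log\mathcal D_a(z)=-\int_0^\infty e^{-tz}j_a(t)\frac{dt}t.$$

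The operator $\partial_s-a\psi'$ intertwines $P_a$ with $P_{-a}$. Applying it to $f$ gives $\mathcal D_{-a}=\frac{k+a}{k-a}\mathcal D_a$. By (6.1) and uniqueness of Laplace transforms,
$$j_a-j_{-a}=\operatorname{erf}(a\sqrt t).$$

Let $a>0$. Then $P_{-a}$ is invertible, and its solution at $z=0$ is $2ae^{-a\psi(s)}\int_s^\infty e^{2a\psi}$. Hence $\mathcal D_{-a}(0)=2a\varrho_a$. The function $j_{-a}$ is $O(\sqrt t)$ at zero and decays exponentially at infinity. So $\mathcal T[j_{-a}]=-\frac12\log(2a\varrho_a)$.

With (6.1), this yields $\mathcal T[j_a+j_{-a}]=-\log\varrho_a$. Substitute into (6.2). ∎

*Proof of Theorem A.* By (3.2), (3.5) and Propositions 3.1, 5.3 and 6.1, $\mathcal T[\theta_M]$ exists and
$$2\log T(M,F)=[\Phi]_\infty-[\Phi]_0-\mathcal T[\theta^\flat].$$
The terms $\log\varrho_a$ cancel, and we obtain (1.5).

On a closed manifold, the Ray–Singer and Reidemeister metrics coincide if the dimension is odd and $F$ is unimodular [Mü]. They also coincide, in any dimension, if the metric on $\det F$ is flat [BZ]. Under the hypotheses of (1.6), $\|\mu\|_R$ is therefore the Reidemeister norm of $\mu$ on the double.

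Double a triangulation of $\bar M$. For each interior cell $\mathsf c$ with mirror image $\mathsf c'$, passing to $\mathsf c\pm\mathsf c'$ has determinant $2^{\operatorname{rank}F}$ in absolute value. Hence
$$-\log\|\mu\|_R=\log\tau(\bar M;\mu_{\rm abs})+\log\tau(\bar M,H;\mu_{\rm rel})-\chi(\bar M,H;F)\log2.$$
Since $\mu_{\rm abs}=\mu_{\rm rel}\otimes\mu_H$, Milnor's multiplicativity theorem [Mi] gives
$$\tau(\bar M;\mu_{\rm abs})=\tau(\bar M,H;\mu_{\rm rel})\,\tau(H;\mu_H).$$
Substituting these two identities into (1.5) proves (1.6). ∎
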